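\documentclass[11pt,twoside]{amsart}

\usepackage[a4paper,inner=3.0cm,outer=2.5cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\coker}{coker}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\KM}{K^{\mathrm M}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Fp}{\mathbf F_p}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
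\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[A vanishing line for K-theory and Gersten injectivity]
{A vanishing line for the K-theory of function fields and Gersten injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(F\) be a field of transcendence degree at most \(d\) over \(\Fp\),
and put \(c_d=2\cdot3^d+2\). We prove that the weight-\(j\) part of
\(K_n(F)\otimes\Q\) vanishes whenever
\[
n+2\ \ge\ c_d\,(n-j+1),
\]
and that the integral motivic cohomology group \(H^{2j-n}(F,\Z(j))\)
vanishes as well. Consequently, for every smooth projective variety over
a finite field, Parshin's conjecture holds for a positive proportion of
the weights of \(K_n\) once \(n\) is large. In a corresponding range of
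weights we obtain Gersten injectivity for every discrete valuation ring
whose residue field has finite transcendence degree over \(\Fp\), and for
local rings of smooth schemes over it. No finite coefficients and no
henselian hypothesis are involved. The proof rests on a theorem about
arbitrary infinite fields: if rational Milnor \(K\)-theory vanishes in
one degree, then the general linear groups satisfy rational homological
stability with slope greater than one. This also yields a vanishing line
for function fields of curves over number fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:introduction}

Let \(V\) be a discrete valuation ring with fraction field \(L\) and
residue field \(k\) of characteristic \(p>0\). Gersten's conjecture
\cite{Gersten} predicts that
\begin{equation}\label{eq:gersten}
K_n(V)\longrightarrow K_n(L)
\end{equation}
is injective. The analogue with finite coefficients is a theorem
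\cite{Gillet,GeisserLevine}. Feld has extended it, for invertible
coefficients, to all henselian valuation rings \cite{FeldValued}. The
rigidity theorem behind that extension has no rational counterpart, and
the injectivity of \eqref{eq:gersten} is open in mixed characteristic,
even after tensoring with \(\Q\).

The kernel of \eqref{eq:gersten} is a quotient of \(K_n(k)\). Parshin's
conjecture implies that this group is torsion once \(n\) exceeds the
transcendence degree of \(k\) \cite{GeisserTate}. We prove part of this
vanishing unconditionally, in every transcendence degree.

\subsection*{Main results}

Write \(K_n(X)^{(j)}\) for the weight-\(j\) eigenspace of the Adams
operations on \(K_n(X)\otimes\Q\). For a field only the weights
\(j\le n\) occur, and weight \(n\) is rational Milnor \(K\)-theory.
Throughout the paper we put
\[
c_d:=2\cdot3^d+2.
\]

\begin{theorem}[vanishing line]\label{thm:intro-field}
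Let \(F\) be a field of transcendence degree at most \(d\) over \(\Fp\).
If \(n+2\ge c_d(n-j+1)\), then
\[
K_n(F)^{(j)}=0
\qquad\text{and}\qquad
H^{2j-n}(F,\Z(j))=0.
\]
\end{theorem}

This is Theorem~\ref{thm:field}. It says that the top
\(\lfloor(n+2)/c_d\rfloor\) of the weights \(1,\dots,n\) are absent from
\(K_n(F)\). The constant depends neither on \(p\) nor on the geometry of
\(F\).

\begin{corollary}[Parshin's conjecture in high weights]
\label{cor:intro-smooth}
Let \(X\) be a smooth scheme of finite type and of dimension at most
\(d\) over a finite field. If \(n+2\ge c_d\bigl(\max(n-j,0)+1\bigr)\),
then
\[
K_n(X)^{(j)}=0
\qquad\text{and}\qquad
H^{2j-n}(X,\Z(j))=0.
\]
\end{corollary}

See Corollary~\ref{cor:smooth}. Properness is not required.

\begin{theorem}[Gersten injectivity in high weights]
\label{thm:intro-gersten}
Let \(\Lambda\) be a discrete valuation ring of residue characteristic
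\(p\), with uniformizer \(\pi\). Let \(R\) be the local ring of a smooth
\(\Lambda\)-scheme at a point of the closed fibre. Assume that
\(\Frac(R/\pi R)\) has transcendence degree at most \(d\) over \(\Fp\).
If \(n+2\ge c_d(n-j+2)\), then
\[
K_n(R)^{(j)}\longrightarrow K_n(\Frac(R))^{(j)}
\]
is injective.
\end{theorem}

This is Theorem~\ref{thm:gersten-smooth}. It covers \(R=\Lambda\), with
arbitrary ramification, and the local rings of smooth \(\Z\)-schemes of
relative dimension \(d\) at points of positive characteristic. For a
discrete valuation ring we also prove the integral statement in motivic
cohomology (Theorem~\ref{thm:gersten-dvr}) and a statement for Milnor
\(K\)-theory (Corollary~\ref{cor:gersten-milnor}).

All three results come from the following one, which holds in every
characteristic.

\begin{theorem}[nilpotence implies improved stability]
\label{thm:intro-stability}
Let \(F\) be an infinite field and let \(M\ge2\). Assume that
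\(\KM_M(F)\) is a torsion group. If \(n+2\ge(M+2)(n-j+1)\), then
\[
H_n\bigl(\GL_j(F),\GL_{j-1}(F);\Q\bigr)=0
\qquad\text{and}\qquad
K_n(F)^{(j)}=0.
\]
\end{theorem}

The two assertions are Theorems~\ref{thm:stability} and
\ref{thm:weights}. A single vanishing in Milnor \(K\)-theory thus forces
vanishing arbitrarily far from the Milnor diagonal. Here is an
application in characteristic zero.

\begin{corollary}[curves over number fields]\label{cor:intro-curves}
Let \(F\) be the function field of a curve of genus \(g\) over a number
field. Then \(K_n(F)^{(j)}=0\) whenever \(n+2\ge(g+5)(n-j+1)\).
\end{corollary}

See Corollary~\ref{cor:curves}.

\begin{remark}[what is not proved]\label{rem:limits}
These results do not settle Gersten's conjecture for discrete valuation
rings, nor Parshin's conjecture. They give no information on weights
below the stated lines. In particular they do not reach the indecomposable
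part of \(K_3\), or the range of the Beilinson--Soul\'e conjecture. The
proportion \(1/c_d\) tends to zero as \(d\) grows, and we have not tried to
optimize it.
\end{remark}

\subsection*{Relation with previous work}

Gersten proved the injectivity of \eqref{eq:gersten} for finite residue
fields \cite{Gersten}, and Dennis--Stein proved it for \(n=2\)
\cite{DennisStein}. Harder's theorem on global function fields
\cite{Harder} gives the rational statement when \(k\) has transcendence
degree one. Gillet--Levine reduced local rings smooth over a discrete
valuation ring to the case of discrete valuation rings
\cite{GilletLevine}. Druzhinin has announced a proof for henselian
essentially smooth local rings \cite{Druzhinin}; we do not use it.

For ramified regular local rings of dimension two the conjecture is false,
both with residue-characteristic coefficients \cite{FeldCounter} and
integrally \cite{OpenAI}. This leaves the smooth case, treated in
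Theorem~\ref{thm:intro-gersten}, as the main open one.

Parshin's conjecture holds for curves by Harder's theorem. In higher
dimension, the results of Soul\'e \cite{SouleChow} and Kahn \cite{Kahn}
concern varieties whose motives are built from those of curves, and
Geisser's theorem \cite{GeisserTate} assumes the conjectures of Tate and
Beilinson. Corollary~\ref{cor:intro-smooth} applies to all varieties, at
the price of restricting the weights. It uses no form of the Tate
conjecture and is independent of the preprint \cite{Sun}.

The deepest input to Theorem~\ref{thm:intro-stability} is the theorem of
Galatius, Kupers and Randal-Williams on the \(E_\infty\)-homology of
general linear groups \cite{GKRW}. Studying stability through the quotient
by the stabilization class is their method. They also obtain a stability
range of slope \(4/3\) when \(K_2(F)\) is torsion, which is the case
\(M=2\). That hypothesis fails for all fields of transcendence degree at
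least two over \(\Fp\). What we add is the passage to arbitrary \(M\),
with no finiteness assumption on \(F^\times\) and no Koszul property of
Milnor \(K\)-theory, together with its consequences for weights and for
Gersten's conjecture. The induction in Section~\ref{sec:exterior} follows
the pattern of the regularity bounds for Tor and for Koszul homology in
\cite{EHU,BCR}.

The hypothesis of Theorem~\ref{thm:intro-stability} is a weak form of a
question of Bass--Tate \cite{BassTate}, which in characteristic \(p\) asks
whether \(M=d+1\) works. Section~\ref{sec:milnor} verifies it with
\(M=2\cdot3^d\), by the counting argument of Tsen and Lang \cite{Lang}.
That section serves only as an input. Any smaller admissible \(M\) improves
the slope in Theorem~\ref{thm:intro-field} to \(1/(M+2)\).

\subsection*{Proof strategy}

Over a finite field, the symbols whose entries have bounded degree
generate a finitely generated group. For long symbols, the
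Chevalley--Warning theorem shows that this group is \(2\)-divisible, so it
is finite. This gives the nilpotence of rational Milnor \(K\)-theory
(Proposition~\ref{prop:milnor}).

Next, the relative homology groups of the \(\GL_r(F)\) form the homology of
a commutative differential graded algebra \(B\). Grade it by the excess of
the homological degree over the rank. Its part of excess zero is the
exterior algebra \(T\) on \(F^\times\otimes\Q\), and its homology of excess
zero is rational Milnor \(K\)-theory. By \cite{GKRW}, the part of excess
\(i\) is a free \(T\)-module generated in ranks at most \(3i\)
(Proposition~\ref{prop:model}).

Nilpotence implies that every product of \(M\) units annihilates the
homology of \(B\). A spectral sequence then shows that the top rank of
this homology grows by at most \(M+1\) from one excess to the next
(Proposition~\ref{prop:regularity}). This is the stability theorem.
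Finally, the operation \(\gamma^j\) vanishes on classes coming from
\(\GL_{j-1}\) and is invertible in weight \(j\). Stability therefore bounds
the weights (Lemma~\ref{lem:rank-weight}).

\subsection*{Organization}

Section~\ref{sec:conventions} sets up weights and gradings.
Section~\ref{sec:milnor} treats Milnor \(K\)-theory, and
Section~\ref{sec:exterior} contains the homological algebra. The stability
theorem is proved in Section~\ref{sec:stability} and the vanishing line in
Section~\ref{sec:weights}. Section~\ref{sec:gersten} deduces Gersten
injectivity. Section~\ref{sec:curves} treats curves over number fields.

\section{Conventions}\label{sec:conventions}

We write \(A_\Q=A\otimes\Q\) for an abelian group \(A\). Indices of
\(K\)-groups and of homology groups are nonnegative integers.

\begin{convention}[weights and motivic cohomology]\label{conv:weights}
For a regular noetherian scheme \(X\) of finite dimension, let
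\(K_n(X)^{(j)}\subseteq K_n(X)_\Q\) be the subspace on which the Adams
operation \(\psi^a\) acts as \(a^j\) for all \(a\ge1\). The group
\(K_n(X)_\Q\) is the direct sum of these subspaces, compatibly with
pullback and with products \cite{SouleOps}.

We define motivic cohomology by Bloch's higher Chow groups:
\(H^{2j-n}(X,\Z(j))=\CH^j(X,n)\). For a field \(F\), this group is zero if
\(j>n\). If \(X\) is smooth over a field, then
\begin{equation}\label{eq:bloch-levine}
K_n(X)^{(j)}\simeq H^{2j-n}(X,\Z(j))_\Q
\end{equation}
by \cite{Bloch,LevineRevisited}. Quillen \(K\)-theory, Milnor \(K\)-theory
and motivic cohomology all commute with filtered colimits of fields.
\end{convention}

\begin{definition}[Gersten injectivity in a given weight]
A regular local ring \(R\) satisfies \emph{Gersten injectivity in degree
\(n\) and weight \(j\)} if the map
\(K_n(R)^{(j)}\to K_n(\Frac(R))^{(j)}\) is injective.
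\end{definition}

Injectivity in degree \(n\) and all weights is equivalent to the
injectivity of \(K_n(R)_\Q\to K_n(\Frac(R))_\Q\).

\begin{convention}[rank, degree and excess]\label{conv:gradings}
A bigraded \(\Q\)-vector space \(W=\bigoplus W_{r,n}\) has a \emph{rank}
\(r\ge0\) and a homological \emph{degree} \(n\). The \emph{excess} of
\(W_{r,n}\) is \(n-r\). Differentials preserve the rank and lower the degree
by one, so they lower the excess by one. Signs depend only on the degree.
We write \(\Sym(W)\) for the free graded-commutative algebra on \(W\), and
\emph{cdga} for a commutative differential graded \(\Q\)-algebra equipped
with a rank grading.
\end{convention}

\section{Nilpotence of Milnor K-theory}\label{sec:milnor}

We need one identity between symbols and one growth estimate.

\begin{lemma}[additive relations]\label{lem:additive}
Let \(F\) be a field and let \(x_1,\dots,x_n\in F^\times\). Suppose that
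\(\sum_{i\in J}x_i\in\{0,1\}\) for some nonempty subset
\(J\subseteq\{1,\dots,n\}\). Then \(\{x_1,\dots,x_n\}=0\) in \(\KM_n(F)\).
\end{lemma}

\begin{proof}
The symbol formed by the \(x_i\) with \(i\in J\) vanishes by
\cite[Lem.~1.3]{Milnor}. Up to sign, it is a factor of
\(\{x_1,\dots,x_n\}\).
\end{proof}

\begin{lemma}[degree filtration]\label{lem:filtration}
Let \(F\) be finitely generated of transcendence degree \(e\) over \(\Fp\).
There are finite \(\Fp\)-subspaces
\(\Fp=L_0\subseteq L_1\subseteq\cdots\subseteq F\) such that:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \(L_hL_{h'}\subseteq L_{h+h'}\) for all \(h,h'\);
\item every element of \(F\) is a quotient of two elements of some \(L_h\);
\item \(\dim L_{3h}/\dim L_h\) tends to \(3^e\) as \(h\to\infty\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators \(t_1,\dots,t_s\) of the field \(F\), and let \(L_h\) be
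the span of their monomials of total degree at most \(h\). Parts (i) and
(ii) are clear. The function \(h\mapsto\dim L_h\) is the affine Hilbert
function of the domain \(\Fp[t_1,\dots,t_s]\), which has Krull dimension
\(e\). For large \(h\) it is therefore a polynomial of degree \(e\). This
gives (iii).
\end{proof}

\begin{proposition}[nilpotence in characteristic \(p\)]\label{prop:milnor}
Let \(F\) be a field of transcendence degree at most \(d\) over \(\Fp\).
Then \(\KM_n(F)\) is a torsion group for \(n\ge2\cdot3^d\).
\end{proposition}

\begin{proof}
We may assume that \(F\) is finitely generated, of transcendence degree
\(e\le d\). Choose \(L_h\) as in Lemma~\ref{lem:filtration}. Let
\(G_h\subseteq\KM_n(F)\) be the subgroup generated by the symbols with all
entries in \(L_h\smallsetminus\{0\}\). It is finitely generated, because
\(L_h\) is a finite set. By multilinearity and
Lemma~\ref{lem:filtration}(ii), the group \(\KM_n(F)\) is the increasing
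union of the \(G_h\). It suffices to show that \(G_h\) is finite for large
\(h\).

Since \(n+1>2\cdot3^e\), Lemma~\ref{lem:filtration}(iii) gives
\begin{equation}\label{eq:count}
(n+1)\dim L_h>2\dim L_{3h}
\end{equation}
for all large \(h\). Fix such an \(h\), and let
\(a_1,\dots,a_n\in L_h\smallsetminus\{0\}\). Consider the equation
\begin{equation}\label{eq:quadric}
a_1s_1^2+\dots+a_ns_n^2=s_0^2,
\qquad s_0,\dots,s_n\in L_h.
\end{equation}
Both sides lie in \(L_{3h}\). In coordinates over \(\Fp\), it is a system
of \(\dim L_{3h}\) homogeneous quadratic equations in \((n+1)\dim L_h\)
unknowns. By \eqref{eq:count} and the Chevalley--Warning theorem
\cite[Ch.~I, \S2]{SerreCourse}, it has a nonzero solution.

Put \(J=\{i\ge1:s_i\ne0\}\). This set is nonempty, since otherwise
\eqref{eq:quadric} forces \(s_0=0\) as well. Put \(u=s_0\) if \(s_0\ne0\),
and \(u=1\) otherwise. Define
\[
x_i=a_i(s_i/u)^2\quad(i\in J),
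\qquad
x_i=a_i\quad(i\notin J).
\]
Then \(\sum_{i\in J}x_i\) equals \(1\) or \(0\), so
\(\{x_1,\dots,x_n\}=0\) by Lemma~\ref{lem:additive}.

Expand this symbol multilinearly. One term is \(\{a_1,\dots,a_n\}\). Every
other term is an even multiple of a symbol whose entries are among the
\(a_i\), the \(s_i\) with \(i\in J\), and \(u\). All of these lie in
\(L_h\smallsetminus\{0\}\). Hence \(\{a_1,\dots,a_n\}\in2G_h\). Thus
\(G_h=2G_h\), and a finitely generated abelian group with this property is
finite.
\end{proof}

\section{Complexes over an exterior algebra}\label{sec:exterior}

Let \(U\) be a \(\Q\)-vector space, of any dimension, and let
\(T=\bigwedge U\), graded by giving \(U\) rank one. In this section a
\emph{module} is a right \(T\)-module graded by ranks \(r\ge0\). We regard
\(\Q=T/UT\) as a left \(T\)-module in rank zero.

\begin{lemma}[ranks of Tor groups]\label{lem:tor}
Let \(H\) be a module which vanishes in ranks greater than \(w\). Then
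\(\Tor_s^T(H,\Q)\) vanishes in ranks greater than \(w+s\).
\end{lemma}

\begin{proof}
The Cartan complex
\[
\cdots\longrightarrow T\otimes S^2U\longrightarrow T\otimes U
\longrightarrow T
\]
is a free resolution of \(\Q\). Here \(S^sU\) is the ordinary symmetric
power, placed in rank \(s\). For finite-dimensional \(U\), this is the
standard linear resolution over an exterior algebra. The general case
follows by taking the filtered colimit over finite-dimensional subspaces.
Therefore \(\Tor_s^T(H,\Q)\) is a subquotient of \(H\otimes S^sU\).
\end{proof}

\begin{proposition}[linear growth of the top rank]\label{prop:regularity}
Let \(M\ge2\), and let \(\cdots\to C_1\to C_0\to0\) be a complex of free
modules with rank-preserving differentials. Assume that, for every
\(i\ge0\):
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \(C_i\) is generated in ranks at most \(3i\);
\item \(H_i(C)\) is annihilated by \(\bigwedge^MU\).
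\end{enumerate}
Then \(H_i(C)\) vanishes in all ranks \(r\ge(M+1)i+M\).
\end{proposition}

\begin{proof}
Put \(H_i=H_i(C)\) and \(w_i=(M+1)i+M-1\). We show by induction on \(i\)
that \(H_i\) vanishes in ranks greater than \(w_i\). Fix \(i\ge0\), and
assume this for all smaller indices.

Since the \(C_i\) are free, there is a first-quadrant spectral sequence of
rank-graded vector spaces
\[
E^2_{s,b}=\Tor^T_s(H_b,\Q)\Longrightarrow H_{s+b}(C\otimes_T\Q).
\]
We claim that \(E^2_{0,i}=H_i/H_iU\) vanishes in each rank \(r>(M+1)i\).

The abutment in total degree \(i\) is a subquotient of
\(C_i\otimes_T\Q\). By (i) it vanishes in rank \(r\), because
\(r>(M+1)i\ge3i\). Hence \(E^\infty_{0,i}\) vanishes in rank \(r\).

No differential leaves the position \((0,i)\). The differentials which
arrive there start at the positions \((s,i-s+1)\) with \(2\le s\le i+1\).
By the induction hypothesis and Lemma~\ref{lem:tor}, the group
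\(E^2_{s,i-s+1}\) vanishes in ranks greater than
\[
w_{i-s+1}+s=(M+1)i-M(s-2).
\]
This number is at most \((M+1)i\). So all incoming differentials vanish in
rank \(r\), and \(E^2_{0,i}=E^\infty_{0,i}=0\) in that rank. This proves
the claim.

The ranks of \(H_i\) are bounded below, so the claim implies that \(H_i\)
is generated in ranks at most \((M+1)i\). By (ii), a generator of rank
\(r\) spans a submodule lying in ranks at most \(r+M-1\). Hence \(H_i\)
vanishes in ranks greater than \((M+1)i+M-1=w_i\).
\end{proof}

The bound does not involve \(\dim U\). This is essential, since we shall
take \(U=F^\times\otimes\Q\).

\section{Stability for general linear groups}\label{sec:stability}

In this section \(F\) is an infinite field and \(\GL_r=\GL_r(F)\), viewed
as a discrete group. Direct sum of vector spaces makes
\(\coprod_{r\ge0}B\GL_r\) an \(E_\infty\)-algebra graded by \(r\). Let
\(\mathbf R\) be its algebra of rational chains. Thus
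\[
H_{r,n}(\mathbf R)=H_n(\GL_r;\Q),
\]
and the product is induced by the block sum of matrices. We write
\(H^{E_\infty}_{r,n}(\mathbf R)\) for the homology of the derived
indecomposables of the augmentation ideal. We use two known results.

\begin{theorem}[Galatius--Kupers--Randal-Williams]\label{thm:gkrw}
One has \(H^{E_\infty}_{r,n}(\mathbf R)=0\) for \(n<2r-2\).
\end{theorem}

\begin{proof}
This is the slope-two vanishing line of \cite[Thm.~B]{GKRW}, tensored with
\(\Q\).
\end{proof}

\begin{theorem}[Suslin]\label{thm:suslin}
Let \(r\ge1\). The map \(H_n(\GL_{r-1};\Z)\to H_n(\GL_r;\Z)\) is an
isomorphism for \(n<r\). The block sum product of \(r\) classes in
\(H_1(\GL_1;\Z)=F^\times\) induces an isomorphism
\[
\KM_r(F)\xrightarrow{\ \sim\ }
\coker\bigl(H_r(\GL_{r-1};\Z)\to H_r(\GL_r;\Z)\bigr).
\]
\end{theorem}

\begin{proof}
See \cite[Thm.~3.4]{Suslin} or \cite[Thm.~3.25]{NesterenkoSuslin}.
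\end{proof}

Over \(\Q\), the homotopy theories of \(E_\infty\)-algebras and of cdgas
agree. We therefore regard \(\mathbf R\) as a cdga whose rank-zero part is
\(\Q\).

\begin{lemma}[minimal model]\label{lem:minimal}
There is a quasi-isomorphism of cdgas
\(f\colon(\Sym(W),\delta)\to\mathbf R\) such that \(W\) lies in ranks
\(r\ge1\), the space \(\delta(W)\) consists of decomposable elements, and
\[
W_{r,n}\simeq H^{E_\infty}_{r,n}(\mathbf R),
\qquad
W_{1,n}\simeq H_n(\GL_1;\Q).
\]
\end{lemma}

\begin{proof}
We construct \(W\) by induction on the rank. Suppose that
\(f\colon\Sym(W_{<r})\to\mathbf R\) has been defined and is a
quasi-isomorphism in ranks less than \(r\). Let \(W_r\) be the homology of
its mapping cone in rank \(r\). Represent each member \(w\) of a homogeneous
basis of \(W_r\) by a pair \((x_w,y_w)\), where \(x_w\in\Sym(W_{<r})\) is a
cycle of rank \(r\) and \(y_w\in\mathbf R\) has boundary \(f(x_w)\). Put
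\(\delta w=x_w\) and \(f(w)=y_w\).

The extended map is a quasi-isomorphism in ranks at most \(r\). Each
\(x_w\) is decomposable, since it has rank \(r\) and involves only
generators of smaller rank. The resulting cdga is built by attaching cells,
so its indecomposables compute the derived indecomposables. They equal
\(W\), with zero differential. For \(r=1\), the construction gives the
homology of the rank-one part of \(\mathbf R\).
\end{proof}

\begin{construction}[the stabilization quotient]\label{con:quotient}
Let \(\sigma\in W_{1,0}=H_0(\GL_1;\Q)\) be the class of a point. It is a
cycle and a polynomial generator of \(\Sym(W)\). Put
\[
B:=\Sym(W)/(\sigma).
\]
Multiplication by \(\sigma\) is injective on \(\Sym(W)\) and induces the
stabilization map on homology. Hence, for \(r\ge1\), there is a long exact
sequence
\begin{equation}\label{eq:les}
H_n(\GL_{r-1};\Q)\to H_n(\GL_r;\Q)\to H_{r,n}(B)\to
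H_{n-1}(\GL_{r-1};\Q)\to H_{n-1}(\GL_r;\Q).
\end{equation}
Comparing it with the sequence of the pair shows that \(H_{r,n}(B)=0\) if
and only if \(H_n(\GL_r,\GL_{r-1};\Q)=0\).

Put \(U:=W_{1,1}=F^\times\otimes\Q\). Its elements are cycles of odd
degree, so they generate an exterior subalgebra \(T=\bigwedge U\) of \(B\)
on which \(\delta\) vanishes. Let \(B_i\subseteq B\) be the part of excess
\(i\). Right multiplication makes \(B_\bullet\) a complex of rank-graded
\(T\)-modules.
\end{construction}

\begin{proposition}[structure of the quotient]\label{prop:model}
The complex \(B_\bullet\) has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \(B_i=0\) for \(i<0\).
\item \(H_{r,r}(B)\simeq\KM_r(F)_\Q\), and this space is spanned by
products of elements of \(U\).
\item For \(i\ge0\), the \(T\)-module \(B_i\) is free and is generated in
ranks at most \(3i\).
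\end{enumerate}
\end{proposition}

\begin{proof}
The algebra \(B\) is free graded-commutative on \(W/\Q\sigma\). Consider a
nonzero generator of rank \(r\) and excess \(i\). If \(r=1\), then
\(i\ge0\), because \(\sigma\) has been removed. For every \(r\),
Theorem~\ref{thm:gkrw} gives \(r+i\ge2r-2\), that is,
\begin{equation}\label{eq:generators}
r\le i+2.
\end{equation}
In particular \(i\ge0\) also when \(r\ge2\). This proves (i).

For (ii), take \(n=r\) in \eqref{eq:les}. By Theorem~\ref{thm:suslin}, the
last map is injective and the cokernel of the first map is
\(\KM_r(F)_\Q\). This cokernel is spanned by products of classes in \(U\),
and the map \(\Sym(W)\to B\) is multiplicative. This proves (ii).

By \eqref{eq:generators}, the generators of excess zero form the space
\(U\oplus W_{2,2}\). We show that \(W_{2,2}=0\). The part of \(B\) of rank
two and degree two is \(\bigwedge^2U\oplus W_{2,2}\), and it consists of
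cycles by (i). The boundaries in it are decomposable, so they lie in
\(\bigwedge^2U\). Hence \(H_{2,2}(B)\) surjects onto \(W_{2,2}\), by a map
which kills products of elements of \(U\). By (ii), these products span
\(H_{2,2}(B)\). So \(W_{2,2}=0\).

It follows that \(B=\Sym(W^+)\otimes T\) as an algebra, where \(W^+\) is the
space of generators of positive excess. A generator of excess \(i\ge1\) has
rank at most \(i+2\le3i\). Rank and excess are both additive, so every
monomial of excess \(i\) in \(\Sym(W^+)\) has rank at most \(3i\). These
monomials form a \(T\)-basis of \(B_i\), which proves (iii).
\end{proof}

\begin{theorem}[nilpotence implies improved stability]\label{thm:stability}
Let \(F\) be an infinite field such that \(\KM_M(F)\) is torsion, where
\(M\ge2\). Then
\[
H_n\bigl(\GL_r(F),\GL_{r-1}(F);\Q\bigr)=0
\qquad\text{whenever}\qquad
n+2\ge(M+2)(n-r+1).
\]
\end{theorem}

\begin{proof}
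The inequality forces \(r\ge1\). By Construction~\ref{con:quotient}, we must
show that \(H_{r,n}(B)=0\). Put \(i=n-r\). If \(i<0\), this follows from
Proposition~\ref{prop:model}(i).

Suppose that \(i\ge0\). By Proposition~\ref{prop:model}(ii) and the
hypothesis on \(F\), we have \(H_{M,M}(B)=0\). Thus each
\(t\in\bigwedge^MU\) is a boundary in \(B\), say \(t=\delta y\). For any
cycle \(z\in B\) we get \(zt=\pm\delta(zy)\). So \(\bigwedge^MU\)
annihilates all the homology of \(B_\bullet\).

Together with Proposition~\ref{prop:model}(iii), this verifies the
hypotheses of Proposition~\ref{prop:regularity}. Hence \(H_{r,n}(B)=0\) if
\(r\ge(M+1)i+M\). Since \(n=r+i\), this condition is equivalent to
\(n+2\ge(M+2)(i+1)\).
\end{proof}

\section{The vanishing line}\label{sec:weights}

We now pass from homology to \(K\)-theory. The next lemma is the standard
relation between rank and weight. Its method is the one Soul\'e used to
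bound the \(\gamma\)-filtration \cite[\S2]{SouleOps}.

\begin{lemma}[rank bounds weight]\label{lem:rank-weight}
Let \(F\) be a field and let \(n,j\ge1\). If the map
\(H_n(\GL_{j-1}(F);\Q)\to H_n(\GL(F);\Q)\) is surjective, then
\(K_n(F)^{(j)}=0\).
\end{lemma}

\begin{proof}
We recall the construction of the operations from \cite[\S1]{SouleOps}. The
operation \(\gamma^j\) on \(K_n(F)\) is induced by a self-map of
\(B\GL(F)^+\). On \(B\GL_r(F)\), this map classifies the virtual
representation \(\gamma^j(\rho_r-r)\), where \(\rho_r\) is the standard
representation. These identifications hold up to homotopy on finite
subcomplexes, which suffices for homology. In the representation ring,
\[
\sum_{a\ge0}\gamma^a(\rho_r-r)\,t^a
=\sum_{a=0}^r\lambda^a(\rho_r)\,t^a(1-t)^{r-a}.
\]
The right-hand side has degree at most \(r\) in \(t\). Hence
\(\gamma^j(\rho_r-r)=0\) for \(r=j-1\).

So the self-map \(\gamma^j\) kills the image of \(H_n(\GL_{j-1}(F);\Q)\),
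which by hypothesis is all of \(H_n(B\GL(F)^+;\Q)\). The rational Hurewicz
map of the \(H\)-space \(B\GL(F)^+\) is injective. Therefore \(\gamma^j=0\)
on \(K_n(F)_\Q\).

For \(n\ge1\), the \(\lambda\)-operations on \(K_n(F)\) are additive and
satisfy \(\psi^a=(-1)^{a-1}a\lambda^a\). Moreover
\(\gamma^j=\sum_{a=1}^j\binom{j-1}{a-1}\lambda^a\). On \(K_n(F)^{(j)}\),
the operation \(\gamma^j\) is thus multiplication by
\[
\sum_{a=1}^j(-1)^{a-1}\binom{j-1}{a-1}a^{j-1}=(-1)^{j-1}(j-1)!.
\]
This number is nonzero, so \(K_n(F)^{(j)}=0\).
\end{proof}

\begin{theorem}[nilpotence bounds the weights]\label{thm:weights}
Let \(F\) be a field such that \(\KM_M(F)\) is torsion, where \(M\ge2\).
Then \(K_n(F)^{(j)}=0\) whenever \(n+2\ge(M+2)(n-j+1)\).
\end{theorem}

\begin{proof}
The inequality forces \(j\ge1\). The group \(K_0(F)_\Q\) has weight zero, so
we may assume that \(n\ge1\). If \(F\) is finite, then \(K_n(F)\) is finite
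\cite{QuillenFinite}. Suppose that \(F\) is infinite.

The inequality remains true when \(j\) is replaced by any \(r\ge j\). By
Theorem~\ref{thm:stability}, the map
\(H_n(\GL_{r-1}(F);\Q)\to H_n(\GL_r(F);\Q)\) is surjective for all
\(r\ge j\). Passing to the colimit gives the hypothesis of
Lemma~\ref{lem:rank-weight}.
\end{proof}

\begin{theorem}[vanishing line in characteristic \(p\)]\label{thm:field}
Let \(F\) be a field of transcendence degree at most \(d\) over \(\Fp\). If
\(n+2\ge c_d(n-j+1)\), then \(K_n(F)^{(j)}=0\) and
\(H^{2j-n}(F,\Z(j))=0\).
\end{theorem}

\begin{proof}
Put \(M=2\cdot3^d\), so that \(c_d=M+2\). The first assertion follows from
Proposition~\ref{prop:milnor} and Theorem~\ref{thm:weights}.

For the second, we may assume that \(F\) is finitely generated and that
\(i=n-j\ge0\). Put \(a=2j-n=j-i\). The hypothesis reads
\(j\ge(M+1)i+M\), and hence
\[
j\ge a\ge M=2\cdot3^d.
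\]
By \eqref{eq:bloch-levine}, the group \(H^a(F,\Z(j))\) is torsion. It is
therefore a quotient of
\(\bigoplus_\ell H^{a-1}(F,\Q_\ell/\Z_\ell(j))\). We show that each summand
vanishes.

Let \(\ell=p\). By Geisser--Levine \cite{GeisserLevine}, motivic cohomology
with coefficients \(\Z/p^\nu(j)\) is concentrated in degree \(j\). Since
\(a-1<j\), the summand is zero.

Let \(\ell\ne p\). Since \(a-1\le j\), the Beilinson--Lichtenbaum theorem
\cite{Voevodsky} identifies the summand with the corresponding Galois
cohomology group. The \(\ell\)-cohomological dimension of \(F\) is at most
\(d+1\) \cite[Ch.~II, \S4.2]{SerreGalois}. We have \(a-1>d+1\), except when
\(d=0\) and \(a=2\). In that case \(F\) is a finite field with \(q\)
elements, and \(H^1(F,\Q_\ell/\Z_\ell(j))\) is the cokernel of
multiplication by \(q^j-1\) on \(\Q_\ell/\Z_\ell\). This cokernel is zero
because \(j\ge1\).
\end{proof}

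\begin{corollary}[smooth schemes over finite fields]\label{cor:smooth}
Let \(X\) be a smooth scheme of finite type and of dimension at most \(d\)
over a finite field. If \(n+2\ge c_d\bigl(\max(n-j,0)+1\bigr)\), then
\(H^{2j-n}(X,\Z(j))=0\) and \(K_n(X)^{(j)}=0\).
\end{corollary}

\begin{proof}
By the coniveau spectral sequence, \(\CH^j(X,n)\) has a finite filtration
whose graded pieces are subquotients of the groups
\[
\bigoplus_{x\in X^{(e)}}\CH^{j-e}(k(x),n),
\qquad 0\le e\le d.
\]
A point of codimension \(e\) has residue field of transcendence degree at
most \(d-e\).

We first check that \(c_d\ge(e+1)c_{d-e}\). Put \(M'=2\cdot3^{d-e}\). The
inequality is equivalent to \((3^e-e-1)M'\ge2e\), which holds because
\(3^e\ge2e+1\) and \(M'\ge2\). With \(i=\max(n-j,0)\), we obtain
\[
n+2\ge c_{d-e}(e+1)(i+1)\ge c_{d-e}(i+e+1)
\ge c_{d-e}\bigl(n-(j-e)+1\bigr).
\]
Theorem~\ref{thm:field} now shows that all the groups above vanish. The
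assertion on \(K\)-theory follows from \eqref{eq:bloch-levine}.
\end{proof}

\section{Gersten injectivity for valuation rings and smooth algebras}
\label{sec:gersten}

We treat discrete valuation rings first. The passage to smooth algebras is
then the reduction of Gillet--Levine.

\begin{theorem}[discrete valuation rings]\label{thm:gersten-dvr}
Let \(V\) be a discrete valuation ring with fraction field \(L\). Assume
that its residue field \(k\) has transcendence degree at most \(d\) over
\(\Fp\). If \(n+2\ge c_d(n-j+2)\), then:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \(K_n(V)^{(j)}\to K_n(L)^{(j)}\) is injective;
\item \(H^{2j-n}(V,\Z(j))\to H^{2j-n}(L,\Z(j))\) is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let \(\iota\colon\Spec(k)\to\Spec(V)\) be the closed immersion. By
localization and d\'evissage \cite{Quillen}, the kernel of
\(K_n(V)_\Q\to K_n(L)_\Q\) is the image of \(\iota_*\). The conormal bundle
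of \(\iota\) is trivial of rank one. The Riemann--Roch theorem without
denominators \cite[Thm.~3]{SouleOps} therefore gives
\(\psi^a\iota_*=a\,\iota_*\psi^a\). So \(\iota_*\) raises weights by one,
and the kernel in weight \(j\) is \(\iota_*K_n(k)^{(j-1)}\). This vanishes
by Theorem~\ref{thm:field}.

(ii) Levine's localization theorem over a discrete valuation ring
\cite[Thm.~1.7]{LevineLocalization} gives an exact sequence
\[
\CH^{j-1}(k,n)\longrightarrow\CH^j(V,n)\longrightarrow\CH^j(L,n)
\longrightarrow\CH^{j-1}(k,n-1),
\]
where the last term is zero if \(n=0\). The hypothesis implies both
\(n+2\ge c_d(n-j+2)\) and \(n+1\ge c_d(n-j+1)\). Theorem~\ref{thm:field}
therefore kills the two outer terms.
\end{proof}

\begin{corollary}[Milnor \(K\)-theory]\label{cor:gersten-milnor}
In the situation of Theorem~\ref{thm:gersten-dvr}, assume that \(k\) is
infinite. Then \(\KM_n(V)_\Q\to\KM_n(L)_\Q\) is injective for
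\(n\ge4\cdot3^d+2\).
\end{corollary}

\begin{proof}
For a local ring with infinite residue field, the kernel of the map from
\(\KM_n\) to \(K_n\) is killed by \((n-1)!\)
\cite[Thm.~4.1]{NesterenkoSuslin}. Units have weight one, so
\(\KM_n(V)_\Q\) embeds in \(K_n(V)^{(n)}\). The assumption on \(n\) says
that \(n+2\ge2c_d\). By Theorem~\ref{thm:gersten-dvr}(i) with \(j=n\), the
composite \(\KM_n(V)_\Q\to K_n(L)_\Q\) is injective. It factors through
\(\KM_n(L)_\Q\).
\end{proof}

\begin{lemma}[Gillet--Levine reduction]\label{lem:gillet-levine}
Let \(\Lambda\) be a discrete valuation ring with uniformizer \(\pi\), and
let \(R\) be the local ring of a smooth \(\Lambda\)-scheme at a point of the
closed fibre. Then \(K_n(R)\to K_n(R_{(\pi)})\) is injective for all \(n\).
\end{lemma}

\begin{proof}
Let \(\mathcal F\) be the exact category of finitely generated torsion
\(R\)-modules which are flat over \(\Lambda\). By the main theorem of
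\cite{GilletLevine}, its inclusion into the category of all finitely
generated \(R\)-modules induces zero on \(K\)-groups.

Suppose that \(\alpha\in K_n(R)\) vanishes over \(R_{(\pi)}\). Then it
vanishes over \(R[1/f]\) for some \(f\notin\pi R\). By localization, it comes
from the \(K\)-theory of finitely generated \(R/f\)-modules. The element
\(\pi\) is prime and does not divide \(f\), so \(R/f\) is flat over
\(\Lambda\). Every finitely generated \(R/f\)-module therefore has a two-term
resolution by \(\Lambda\)-flat ones. By Quillen's resolution theorem,
\(\alpha\) comes from \(K_n(\mathcal F)\). Hence \(\alpha=0\).
\end{proof}

\begin{theorem}[smooth algebras]\label{thm:gersten-smooth}
In the situation of Lemma~\ref{lem:gillet-levine}, assume that
\(\Frac(R/\pi R)\) has transcendence degree at most \(d\) over \(\Fp\). Then
\(R\) satisfies Gersten injectivity in degree \(n\) and weight \(j\)
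whenever \(n+2\ge c_d(n-j+2)\).
\end{theorem}

\begin{proof}
The ring \(V=R_{(\pi)}\) is a discrete valuation ring with fraction field
\(\Frac(R)\) and residue field \(\Frac(R/\pi R)\). In the composite
\[
K_n(R)^{(j)}\longrightarrow K_n(V)^{(j)}\longrightarrow
K_n(\Frac(R))^{(j)},
\]
the first map is injective by Lemma~\ref{lem:gillet-levine} and the second by
Theorem~\ref{thm:gersten-dvr}(i).
\end{proof}

\section{An application to curves over number fields}\label{sec:curves}

The argument of Section~\ref{sec:milnor} needs a finite field of constants.
For curves over number fields, the Riemann--Roch theorem replaces it, with a
bound that depends on the genus.

\begin{lemma}[generation by one linear system]\label{lem:generation}
Let \(C\) be a smooth projective connected curve of genus \(g\) over an
algebraically closed field \(E\), and let \(P\in C(E)\). Put
\(H=H^0(C,\mathcal O((2g+1)P))\). Then \(\dim H=g+2\), and
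\(H\smallsetminus\{0\}\) generates the group \(E(C)^\times\).
\end{lemma}

\begin{proof}
The dimension is given by Riemann--Roch. Let \(\Delta\) be the group
generated by the divisors of nonzero elements of \(H\). Since \(H\) contains
the constants, it suffices to show that every principal divisor lies in
\(\Delta\).

Let \(S\subseteq\Div(C)/(\Delta+\Z P)\) be the set of classes of effective
divisors of degree \(g\). It contains zero, which is the class of \(gP\).
Let \(A\) be effective of degree \(g+1\). As \(\dim H=g+2\), some member of
\(|(2g+1)P|\) has the form \(A+A'\) with \(A'\) effective of degree \(g\).
Hence the class of \(A\) lies in \(-S\). This shows that
\(S+[x]\subseteq-S\) for every point \(x\). Taking \(x=P\) gives \(S=-S\).
Thus \(S\) is stable under adding and subtracting points, and it is the
whole group.

Now let \(D\) be principal. By the above and a comparison of degrees,
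\(D\equiv A-gP\) modulo \(\Delta\) for some effective \(A\) of degree \(g\).
Then \(A-gP\) is principal, and it is the divisor of an element of
\(H^0(C,\mathcal O(gP))\subseteq H\). So \(D\in\Delta\).
\end{proof}

\begin{proposition}[nilpotence for curves]\label{prop:curves}
Let \(C\) be a smooth projective geometrically connected curve of genus
\(g\) over a number field \(E\). Then \(\KM_{g+3}(E(C))\) is torsion.
\end{proposition}

\begin{proof}
By the transfer in Milnor \(K\)-theory, we may replace \(E\) by its
algebraic closure \(\overline\Q\). Let \(H\) be as in
Lemma~\ref{lem:generation}. It suffices to treat symbols with entries in
\(H\smallsetminus\{0\}\).

Let \(a_1,\dots,a_m\in H\smallsetminus\{0\}\) with \(m\ge g+2\). The
elements \(1,a_1,\dots,a_m\) of \(H\) are linearly dependent. So there are a
nonempty set \(J\) and constants \(b_i\in\overline\Q{}^\times\), for
\(i\in J\), such that \(\sum_{i\in J}b_ia_i\in\{0,1\}\). Put \(b_i=1\) for
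\(i\notin J\). Lemma~\ref{lem:additive} gives
\(\{b_1a_1,\dots,b_ma_m\}=0\). Expanding, we see that
\(\{a_1,\dots,a_m\}\) is an integral combination of symbols which have all
entries in \(H\) and at least one constant entry.

Apply this with \(m=g+3\), and then again to the remaining \(g+2\) entries
of each resulting symbol. We obtain a combination of symbols with two
constant entries. These are torsion, because \(K_2\) of every number field
is torsion \cite{Garland}.
\end{proof}

\begin{corollary}[vanishing line for curves]\label{cor:curves}
In the situation of Proposition~\ref{prop:curves}, one has
\(K_n(E(C))^{(j)}=0\) whenever \(n+2\ge(g+5)(n-j+1)\).
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:weights} with \(M=g+3\).
\end{proof}

\end{document}
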